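\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=70pt]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\newcommand{\K}{\mathbb{K}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Dist}{\mathrm{Dist}}
\newcommand{\im}{\mathrm{im}}
\newcommand{\coker}{\mathrm{coker}}

\newtheorem{introtheorem}{Theorem}
\newtheorem{introcorollary}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theequation}{\thesection-\arabic{equation}}

\begin{document}

\title{Good $p$-filtrations for $\mathrm{G}_2$}
\author{Claude}
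\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Donkin's good $(p,r)$-filtration conjecture is false for the group of type
$\mathrm{G}_2$, for every prime $p\geq 7$ and every $r\geq 1$. The counterexample is built from a
square of maps between Weyl modules and a loop in the quiver of the first Frobenius kernel.
It also shows that, for this group, neither a tensor product criterion nor the vanishing of all
higher extension groups can characterize good $p$-filtrations.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\K$ be an algebraically closed field of characteristic $p>0$, and let $G$ be a simple, simply
connected algebraic group over $\K$ with Coxeter number $h$. We write $L(\sigma)$, $\Delta(\sigma)$,
$\nabla(\sigma)$ and $T(\sigma)$ for the simple, Weyl, dual Weyl and indecomposable tilting modules
of highest weight $\sigma$. Further, $\St_r$ is the $r$th Steinberg module and $(-)^{(r)}$ is the
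$r$th Frobenius twist.

For $G=\mathrm{SL}_2$, Tubbenhauer--Wedrich \cite{TW} present the category of tilting modules by a
quiver whose arrows change the $p$-adic digits of the highest weight. One would like to know how
much of this separation into digits survives in higher rank. On the level of modules, the
expectation was made precise by Donkin in 1990, following a question of Jantzen \cite{Jan80}.

A \emph{good filtration} of a $G$-module is a filtration with layers $\nabla(\sigma)$. A
\emph{good $(p,r)$-filtration} is a filtration with layers
\[
L(\kappa)\otimes\nabla(\sigma)^{(r)},\qquad \kappa\text{ $p^r$-restricted},\quad\sigma\text{ dominant}.
\]
For $r=1$ one speaks of a \emph{good $p$-filtration}. Donkin's \emph{$(p,r)$-filtration conjecture}
predicts that, for a finite-dimensional $G$-module $M$,
\begin{equation}\label{eq:conj}
M\text{ has a good $(p,r)$-filtration}
\iff
\St_r\otimes M\text{ has a good filtration}.
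\end{equation}
This is true for $\mathrm{SL}_2$ \cite{And01}. The counterexamples in the literature all need $p<h$.
In this paper we show that \eqref{eq:conj} fails in rank two, however large $p$ is.

\subsection*{The main result}

\begin{introtheorem}\label{thm:main}
Let $G$ be of type $\mathrm{G}_2$, let $p\geq 7$ and let $r\geq 1$. There is a finite-dimensional
$G$-module $M_r$ such that $\St_r\otimes M_r$ has a good filtration, while $M_r$ has no good
$(p,r)$-filtration.
\end{introtheorem}

The module $M=M_1$ is the cokernel of an injection between two modules with good $p$-filtrations.
So the conjecture cannot be repaired by changing the test object.

\begin{introcorollary}\label{cor:main}
Let $G$ be of type $\mathrm{G}_2$ and $p\geq 7$. Among finite-dimensional modules $Z$, those with a
good $p$-filtration are not characterized by any condition of either of the following forms.
\begin{enumerate}
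\item[(a)] $X\otimes Z$ has a good filtration for all $X$ in a fixed class of finite-dimensional modules.
\item[(b)] $\Ext^i_G(X,Z)=0$ for all $i>0$ and all $X$ in a fixed class of modules.
\end{enumerate}
\end{introcorollary}

\subsection*{The module $M$ in a nutshell}

Let $\alpha$ and $\beta$ be the short and the long simple root, $\theta$ the highest root and $\g$
the adjoint module. Put $\lambda=p\rho$ and $\mu=\lambda-\alpha-2\beta$.

\begin{itemize}
\item \emph{A square.} The Serre relation gives a complex
\[
\nabla(\lambda)\xrightarrow{\;u\;}P=\nabla(\lambda-\alpha)\oplus\nabla(\lambda-\beta)
\xrightarrow{\;d\;}\nabla(\mu).
\]
It lowers the highest weight by $\alpha+2\beta$, an amount which does not depend on $p$.

\item \emph{A loop.} The quiver of the first Frobenius kernel $G_1$ has $14$ arrows from the trivial
module to $L=L(p\theta-\beta)$, and $14$ arrows back, on which $G$ acts as on $\g^{(1)}$. The symmetric
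square $S=\mathrm{Sym}^2\g$ of the resulting paths survives the relations.

\item \emph{Closing up.} Since $\alpha+2\beta$ is a weight of $S$, the loop can regain the weight
lost in the square. This gives a map $m\colon S\otimes\nabla(\mu)\to\nabla(\lambda)$.
\end{itemize}

In $M$, the multiplicity space of the trivial $G_1$-module is $P$, and the loop acts on it by
$um(1\otimes d)$. This action squares to zero, but it kills neither summand of $P$. Thus neither
summand can come first in a good $p$-filtration.

\subsection*{A word about the proof of Theorem \ref{thm:main}}

We construct the square in Section \ref{sec:square} and the loop in Section \ref{sec:loop}, and we
glue them in Section \ref{sec:module}. The outside input is listed in Section \ref{sec:layers}. In
particular, we never need the character of $L$.

\subsection*{Relations to other work}

Andersen \cite{And01} proved the implication ``$\Rightarrow$'' in \eqref{eq:conj} for $p\geq 2h-2$.
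Kildetoft--Nakano \cite{KN} deduced it from Donkin's tilting module conjecture \cite{Don93}, and
Sobaje \cite{Sob} showed that ``$\Leftarrow$'' implies that conjecture. The closest earlier work is by
Bendel--Nakano--Pillen--Sobaje. They disproved both conjectures for $\mathrm{G}_2$ and $p=2$
\cite{BNPS20}, and then for further groups with $p=2,3$ \cite{BNPS-II}; see \cite{BNPS-IV} for a
survey.

Our mechanism is different from theirs. In our setting the tilting module conjecture is true.
Moreover, for $p\geq h(h-2)=24$ every dual Weyl module has a good $p$-filtration \cite{And19}.

The separate ingredients are classical. The square is a piece of the
Bernstein--Gelfand--Gelfand complex \cite{BGG} reduced modulo $p$, cf.\ \cite{CP}. Weights such as
$p\theta-\beta$ are known to carry first $G_1$-cohomology \cite{Jan91}.

\subsection*{What is not proved here}

Theorem \ref{thm:main} is a negative result for a single group. It falls well short of a higher
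rank version of the presentation in \cite{TW}, which we do not obtain. We do not treat
$\mathrm{G}_2$ for $p=3,5$, and the construction does not apply to $\mathrm{SL}_3$ or
$\mathrm{Sp}_4$, see Remark \ref{rem:others}.

\section{Frobenius layers}\label{sec:layers}

From here on $G$ has type $\mathrm{G}_2$, so that $h=6$, and $p\geq 7$. Modules are rational and
finite-dimensional. We use the conventions of \cite{Jan03}, and we regard $Y$ and $Y^{(1)}$ as the
same vector space. We abbreviate $\St=\St_1$, and we call a module \emph{good} if it has a good
filtration.

\subsection{Weights and generators}

We write a weight $\sigma$ as $(\langle\sigma,\alpha^\vee\rangle,\langle\sigma,\beta^\vee\rangle)$. Then
\[
\alpha=(2,-1),\qquad\beta=(-3,2),\qquad\rho=(1,1),\qquad\theta=3\alpha+2\beta=(0,1).
\]
Since $w_0=-1$, simple modules are self-dual and $\Delta(\sigma)^*\cong\nabla(\sigma)$. We have
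$\g\cong\Delta(\theta)\cong L(\theta)\cong\nabla(\theta)$.

The Chevalley generators are $E_\gamma,F_\gamma$ for $\gamma\in\{\alpha,\beta\}$. As $p>3$, the
elements $F_\alpha,F_\beta$ generate the Lie algebra $\n^-$. A \emph{maximal vector} is a non-zero
weight vector killed by all $E_\gamma^{(k)}$ with $k>0$. A maximal vector of weight $\sigma$ is the
image of the generator $v_\sigma\in\Delta(\sigma)$ under a unique homomorphism.

\subsection{Known results}

We use the following four facts.

\begin{enumerate}
\item[(F1)] Good modules are closed under extensions, direct summands, cokernels of injections and
tensor products. If $Y$ is good, then $H^i(G,Y)=0$ for $i>0$, and $\dim\Hom_G(\Delta(\sigma),Y)$ is
the coefficient of $\mathrm{ch}\,\nabla(\sigma)$ in $\mathrm{ch}\,Y$. See \cite[Chapter II.4]{Jan03}.

\item[(F2)] $\St_r\otimes\nabla(\sigma)^{(r)}\cong\nabla\big((p^r-1)\rho+p^r\sigma\big)$. See
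\cite[II.3.19]{Jan03}.

\item[(F3)] Since $p>h$, we have $H^1(G_1,\K)=0$ and $H^2(G_1,\K)\cong(\g^*)^{(1)}$. See \cite{AJ,FP}.

\item[(F4)] The tilting module conjecture holds for $\mathrm{G}_2$ if $p\neq 2$; see \cite{BNPS-III}
and \cite[Section 3.1]{BNPS-IV}. In particular, $Q=T(2(p-1)\rho)$ restricts to the projective cover
of the trivial $G_1$-module. By \cite{KN} it also follows that $\St\otimes L(\kappa)$ is good for
every $p$-restricted $\kappa$.
\end{enumerate}

The next lemma is the known direction of \eqref{eq:conj}, see \cite{And01,KN}.

\begin{lemma}\label{lem:easy}
If $Z$ has a good $p$-filtration, then $\St\otimes Z$ is good.
\end{lemma}

\begin{proof}
We may assume $Z=L(\kappa)\otimes\nabla(\sigma)^{(1)}$. The self-dual module $\St$ is a summand of
$\St^{\otimes 3}$. Hence $\St\otimes Z$ is a summand of
$\St\otimes\big(\St\otimes L(\kappa)\big)\otimes\big(\St\otimes\nabla(\sigma)^{(1)}\big)$, which is good by
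(F1), (F2) and (F4).
\end{proof}

\begin{definition}
The \emph{multiplicity space of the trivial $G_1$-module} in a $G$-module $Z$ is the $G$-module
$\Psi(Z)=\Hom_{G_1}(Q,Z)^{(-1)}$.
\end{definition}

By (F4) the functor $\Psi$ is exact. For $p$-restricted $\kappa\neq 0$ we have
\begin{equation}\label{eq:psi}
\Psi(\K)\cong\K,\qquad\Psi(L(\kappa))=0,\qquad\Psi(Z\otimes Y^{(1)})\cong\Psi(Z)\otimes Y,
\end{equation}
and the last isomorphism is natural in $Z$ and $Y$.

\subsection{The symmetric square of the adjoint module}

Let $S=\mathrm{Sym}^2\g$. This is a self-dual summand of $\g\otimes\g$, and so it is good.

\begin{lemma}\label{lem:h2}
We have $H^2(G,S^{(1)})=0$.
\end{lemma}

\begin{proof}
By (F3), the terms of total degree two in the Lyndon--Hochschild--Serre spectral sequence for
$G_1\subset G$ are $H^2(G,S)$, $0$ and $\Hom_G(\g,S)$. The first vanishes by (F1). In characteristic
zero, the symmetric square of the adjoint module is the sum of the simple modules of highest weights
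$(0,2)$, $(2,0)$ and $(0,0)$, of dimensions $77$, $27$ and $1$. So the last term vanishes by (F1) as well.
\end{proof}

\section{A square of Weyl modules}\label{sec:square}

We fix the dominant weights
\[
\lambda=(p,p),\quad\lambda-\alpha=(p-2,p+1),\quad\lambda-\beta=(p+3,p-2),\quad
\mu=\lambda-\alpha-2\beta=(p+4,p-3),
\]
and we put $P=\nabla(\lambda-\alpha)\oplus\nabla(\lambda-\beta)$. This section proves the following.

\begin{proposition}\label{prop:square}
There are homomorphisms
\[
u\colon\nabla(\lambda)\to P,\qquad d\colon P\to\nabla(\mu),\qquad
m\colon S\otimes\nabla(\mu)\to\nabla(\lambda)
\]
with the following properties.
\begin{enumerate}
\item[(a)] $du=0$.
\item[(b)] For $\gamma=\alpha$ and for $\gamma=\beta$, the map $um(1\otimes d)\colon S\otimes P\to P$ is
non-zero on $S\otimes\nabla(\lambda-\gamma)$.
\end{enumerate}
\end{proposition}

We construct the dual maps, which go between Weyl modules.

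\subsection{Vectors of small depth}

An element of the enveloping algebra $U(\n^-)$ has \emph{depth} $(a,b)$ if its weight is
$-a\alpha-b\beta$. We compare depths entry by entry. Recall that $U(\n^-)$ has no zero divisors.

\begin{lemma}\label{lem:depth}
Let $\sigma$ be dominant. Assume $a,b<p$, $a\leq\langle\sigma,\alpha^\vee\rangle$ and
$b\leq\langle\sigma,\beta^\vee\rangle$. Then $x\mapsto xv_\sigma$ is a bijection from the elements of
$U(\n^-)$ of depth $(a,b)$ to the weight space $\Delta(\sigma)_{\sigma-a\alpha-b\beta}$.
\end{lemma}

\begin{proof}
All exponents in a PBW monomial of depth $(a,b)$ are smaller than $p$. So $U(\n^-)\to\Dist(U^-)$ is
bijective in this depth, and our map is surjective. For $1\neq w\in W$ there is a simple root
$\gamma$ with $w\cdot\sigma\leq\sigma-(\langle\sigma,\gamma^\vee\rangle+1)\gamma$. Hence only $w=1$
contributes to Kostant's multiplicity formula, and the two spaces have the same dimension.
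\end{proof}

\subsection{The four sides}

Define non-zero elements of $U(\n^-)$ by
\[
X_\alpha=F_\beta^2,\qquad X_\beta=2F_\beta F_\alpha-F_\alpha F_\beta.
\]

\begin{lemma}\label{lem:sides}
For $\gamma\in\{\alpha,\beta\}$ there are homomorphisms
\[
i_\gamma\colon\Delta(\lambda-\gamma)\to\Delta(\lambda),\ v_{\lambda-\gamma}\mapsto F_\gamma v_\lambda,
\qquad
j_\gamma\colon\Delta(\mu)\to\Delta(\lambda-\gamma),\ v_\mu\mapsto X_\gamma v_{\lambda-\gamma}.
\]
They satisfy $i_\alpha j_\alpha=i_\beta j_\beta$.
\end{lemma}

\begin{proof}
The four proposed images are non-zero by Lemma \ref{lem:depth}. They are killed by all
$E_\gamma^{(k)}$ with $k>2$ for weight reasons. So, as $p>2$, it suffices to check that $E_\alpha$
and $E_\beta$ kill them.

For $F_\gamma v_\lambda$ this follows from $\langle\lambda,\gamma^\vee\rangle=p$. For
$v=v_{\lambda-\alpha}$ we have $E_\alpha F_\beta^2v=0$ and
$E_\beta F_\beta^2v=2\big((p+1)-1\big)F_\beta v=0$. For $v=v_{\lambda-\beta}$ we have
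\begin{align*}
E_\alpha X_\beta v&=\big(2(p+3)-(p+6)\big)F_\beta v=0,\\
E_\beta X_\beta v&=\big(2(p-1)-(p-2)\big)F_\alpha v=0.
\end{align*}
Finally, $i_\gamma j_\gamma(v_\mu)=X_\gamma F_\gamma v_\lambda$. The equation
$X_\alpha F_\alpha=X_\beta F_\beta$ is the Serre relation $[F_\beta,[F_\beta,F_\alpha]]=0$.
\end{proof}

\subsection{Returning to the top}

\begin{lemma}\label{lem:return}
There is a non-zero homomorphism $\varphi\colon\Delta(\lambda)\to S\otimes\Delta(\mu)$. For any such
$\varphi$ and each $\gamma\in\{\alpha,\beta\}$ we have $(1\otimes j_\gamma)\varphi\, i_\beta\neq 0$.
\end{lemma}

\begin{proof}
Every weight $a\alpha+b\beta$ of $S$ satisfies
\begin{equation}\label{eq:box}
|a|\leq 6,\qquad|b|\leq 4.
\end{equation}
In characteristic zero, the multiplicity of $\Delta(\lambda)$ in $S\otimes\Delta(\mu)$ is
$\sum_{w\in W}(-1)^{\ell(w)}\dim S_{w\cdot\lambda-\mu}$. For $w\neq 1$ we have
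$w\cdot\lambda-\mu\leq\alpha+2\beta-(p+1)\gamma$ for some simple root $\gamma$. As $p+1\geq 8$, this
violates \eqref{eq:box}. So the multiplicity equals $\dim S_{\alpha+2\beta}$. This is positive,
because $\alpha+2\beta=\beta+(\alpha+\beta)$ is a sum of two roots.

Scale a maximal vector of weight $\lambda$ so that it is primitive in the lattice
$\mathrm{Sym}^2(\g_{\mathbb Z})\otimes\Delta_{\mathbb Z}(\mu)$. Its reduction modulo $p$ is a maximal
vector, which defines $\varphi$.

For the second claim, choose a basis $(s_k)$ of $S$ consisting of weight vectors, of weights $\nu_k$.
By \eqref{eq:box} and Lemma \ref{lem:depth} we can write
\[
\varphi(v_\lambda)=\sum_k s_k\otimes x_kv_\mu,
\]
where $x_k\in U(\n^-)$ has weight $\alpha+2\beta-\nu_k$, and hence depth at most $(5,2)$. The image of
$v_{\lambda-\beta}$ under $(1\otimes j_\gamma)\varphi\, i_\beta$ is
\[
\sum_k s_k\otimes F_\beta x_kX_\gamma v_{\lambda-\gamma}
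+\sum_k F_\beta s_k\otimes x_kX_\gamma v_{\lambda-\gamma}.
\]
Among the indices with $x_k\neq 0$, pick $l$ such that $\nu_l$ is maximal. The second sum then has no
$s_l$-component. The $s_l$-component of the first sum is $F_\beta x_lX_\gamma v_{\lambda-\gamma}$.

The element $F_\beta x_lX_\gamma\in U(\n^-)$ is non-zero. Its depth is at most $(5,5)$ for
$\gamma=\alpha$, and at most $(6,4)$ for $\gamma=\beta$. Since $p\geq 7$, Lemma \ref{lem:depth} applies
to $\lambda-\alpha=(p-2,p+1)$ and to $\lambda-\beta=(p+3,p-2)$, respectively. Thus
$F_\beta x_lX_\gamma v_{\lambda-\gamma}\neq 0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:square}]
Let $u$, $d$ and $m$ be the duals of $(i_\alpha,i_\beta)$, $(j_\alpha,-j_\beta)$ and $\varphi$, where
we identify $S^*$ with $S$. Then (a) follows from Lemma \ref{lem:sides}, and (b) from
Lemma \ref{lem:return}.
\end{proof}

We also record that $P$ has only two submodules with which a good filtration could start.

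\begin{lemma}\label{lem:summands}
A submodule of $P$ that is isomorphic to a dual Weyl module is one of the two summands
$\nabla(\lambda-\alpha)$ and $\nabla(\lambda-\beta)$.
\end{lemma}

\begin{proof}
Comparing socles, its highest weight is $\lambda-\alpha$ or $\lambda-\beta$. These two weights are
incomparable, so there is no non-zero map between the two summands in either direction.
\end{proof}

\section{A loop at the trivial module}\label{sec:loop}

Let $L=L(p\theta-\beta)$. Its highest weight $(3,p-2)$ is $p$-restricted and non-zero, so $L$ is a
non-trivial simple $G_1$-module. Fix a basis $g_1,\dots,g_{14}$ of $\g$.

\subsection{The arrows}

\begin{lemma}\label{lem:arrows}
There are classes $\eta\in\Ext^1_G(\K,L\otimes\g^{(1)})$ and $\xi\in\Ext^1_G(L,\g^{(1)})$ whose
restrictions to $G_1$ have the form
\[
\sum_{i}\eta_i\otimes g_i\in\Ext^1_{G_1}(\K,L)\otimes\g,
\qquad
\sum_{i}\xi_i\otimes g_i\in\Ext^1_{G_1}(L,\K)\otimes\g,
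\]
where the $\eta_i$ are linearly independent, and so are the $\xi_i$.
\end{lemma}

\begin{proof}
Let $v=v_{p\theta}$. Then $F_\alpha v=0$, and $F_\beta v$ is a maximal vector of weight
$p\theta-\beta$. Let $R$ be the submodule it generates, which is proper and has head $L$.

The image of $v$ in $\Delta(p\theta)/R$ is killed by $F_\alpha$ and $F_\beta$, and its weight is
divisible by $p$. So it is killed by $\g$, and therefore fixed by $G_1$. As $G_1$ is normal, it acts
trivially on all of $\Delta(p\theta)/R$. This module is thus the twist of a non-zero quotient of
$\Delta(\theta)=\g$. Dividing $\Delta(p\theta)$ by the radical of $R$, we get an extension
\begin{equation}\label{eq:ext}
0\to L\to Z\to\g^{(1)}\to 0.
\end{equation}
It does not split, because $Z$ has simple head.

The connecting map $\g^{(1)}\to H^1(G_1,L)$ of \eqref{eq:ext} is $G$-equivariant. If it were zero,
then the $G$-submodule $Z^{G_1}$ would be a complement to $L$, as $L^{G_1}=0$. Since $\g$ is simple,
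the connecting map is injective. Using $\g^*\cong\g$ and $L^*\cong L$, we let $\eta$ be the class
adjoint to \eqref{eq:ext}, and $\xi$ the class of the dual extension.
\end{proof}

\subsection{Composing the arrows}

Let $\overline N$ be the extension of $\K$ by $L\otimes\g^{(1)}$ with class $\eta$. Tensoring $\xi$
with $\g^{(1)}$ and pushing out along the multiplication $\g\otimes\g\to S$ gives a second extension
\begin{equation}\label{eq:lower}
0\to S^{(1)}\to N_0\to L\otimes\g^{(1)}\to 0.
\end{equation}

\begin{proposition}\label{prop:loop}
There is a $G$-module $N$ with submodules $S^{(1)}\subset N_0\subset N$ such that $N/S^{(1)}$ is
isomorphic to $\overline N$, as an extension of $\K$ by $L\otimes\g^{(1)}$. Moreover, the extension
$0\to S\to\Psi(N)\to\K\to 0$ splits.
\end{proposition}

\begin{proof}
From \eqref{eq:lower} we get the exact sequence
\[
\Ext^1_G(\K,N_0)\to\Ext^1_G(\K,L\otimes\g^{(1)})\to H^2(G,S^{(1)}).
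\]
The last term is zero by Lemma \ref{lem:h2}. So $\eta$ lifts to an extension $N$ of $\K$ by $N_0$.
The second claim follows from \eqref{eq:psi} and $H^1(G,S)=0$.
\end{proof}

\section{The module $M$}\label{sec:module}

\subsection{Construction}

Put $Y=\g\otimes\nabla(\mu)$, which is a good module. Let $N'$ be the pushout of
$N\otimes\nabla(\mu)^{(1)}$ along
\[
m^{(1)}\colon\big(S\otimes\nabla(\mu)\big)^{(1)}\to\nabla(\lambda)^{(1)}.
\]
From bottom to top, $N'$ has the layers $\nabla(\lambda)^{(1)}$, $L\otimes Y^{(1)}$ and
$\nabla(\mu)^{(1)}$. Write $\iota\colon\nabla(\lambda)^{(1)}\to N'$ for the inclusion and
$\pi\colon N'\to\nabla(\mu)^{(1)}$ for the projection. The pullback
\[
V=\{(x,s)\in N'\oplus P^{(1)}\mid\pi(x)=d(s)\}
\]
has the layers $\nabla(\lambda)^{(1)}$, $L\otimes Y^{(1)}$ and $P^{(1)}$. So it has a good $p$-filtration.

\begin{definition}
Since $\pi\iota=0=du$, we have an injective homomorphism
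\[
\delta\colon\nabla(\lambda)^{(1)}\to V,\qquad t\mapsto\big(\iota(t),-u(t)\big).
\]
We define $M=\coker(\delta)$.
\end{definition}

\begin{proposition}\label{prop:good}
The module $\St\otimes M$ is good.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:easy}, it is the cokernel of an injection between good modules. Now use (F1).
\end{proof}

\subsection{The layers}

Put $B=\im(u)$ and $A=P/B$, and let $\bar d\colon A\to\nabla(\mu)$ be induced by $d$. We regard
$\psi=um$ as a map $S\otimes\nabla(\mu)\to B$.

For vector spaces $C,C'$ and $G_1$-modules $Z,Z'$ we identify
\[
\Ext^1_{G_1}(Z\otimes C,Z'\otimes C')=\Hom_\K\big(C,\Ext^1_{G_1}(Z,Z')\otimes C'\big).
\]

\begin{lemma}\label{lem:layers}
The module $M$ has submodules $B^{(1)}\subset D\subset M$ with $D/B^{(1)}\cong L\otimes Y^{(1)}$ and
$M/D\cong A^{(1)}$, such that the following hold.
\begin{enumerate}
\item[(a)] Over $G_1$, the extension $D$ has the class
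\[
Y\to\Ext^1_{G_1}(L,\K)\otimes B,\qquad g\otimes t\mapsto\sum_i\xi_i\otimes\psi(g_ig\otimes t).
\]
\item[(b)] Over $G_1$, the extension $M/B^{(1)}$ has the class
\[
A\to\Ext^1_{G_1}(\K,L)\otimes Y,\qquad s\mapsto\sum_i\eta_i\otimes\big(g_i\otimes\bar d(s)\big).
\]
\item[(c)] There is an isomorphism $\Psi(M)\cong P$ under which $\Psi(M)\to\Psi(M/D)=A$ is the
quotient map.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D$ be the image of $\ker(\pi)\oplus 0\subset V$ in $M$. The second projection identifies $M/D$
with $A^{(1)}$. The submodule $\ker(\pi)\oplus 0$ meets $\im(\delta)$ in $\iota(\ker u)\oplus 0$. Hence
$D$ is the pushout of $N_0\otimes\nabla(\mu)^{(1)}$ along $\psi^{(1)}$. Together with the definition
\eqref{eq:lower} of $N_0$, this gives (a).

The module $M/B^{(1)}$ is the quotient of $V$ by $\im(\iota)\oplus B^{(1)}$. So it is the pullback of
$\overline N\otimes\nabla(\mu)^{(1)}$ along $\bar d^{(1)}$, which gives (b).

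By Proposition \ref{prop:loop} and \eqref{eq:psi}, we can identify $\Psi(N')$ with
$\nabla(\lambda)\oplus\nabla(\mu)$, so that $\Psi(\iota)$ is the inclusion and $\Psi(\pi)$ is the
projection. As $\Psi$ is exact, this identifies $\Psi(V)$ with $\nabla(\lambda)\oplus P$, and
$\Psi(\delta)$ with $t\mapsto(t,-u(t))$. The map $(t,s)\mapsto u(t)+s$ induces the isomorphism in (c).
\end{proof}

\subsection{There is no good $p$-filtration}

\begin{proposition}\label{prop:bad}
The module $M$ has no good $p$-filtration.
\end{proposition}

\begin{proof}
Suppose that it has one. The $G_1$-composition factors of $M$ are $\K$ and $L$. So each layer has
the form $\nabla(\sigma)^{(1)}$ or $L\otimes\nabla(\sigma)^{(1)}$. Layers of the first kind occur,
since $\Psi(M)\neq 0$. Let $M''\subset M'$ be the lowest step of that kind. Then
$M'/M''\cong\nabla(\sigma)^{(1)}$, and all $G_1$-composition factors of $M''$ are isomorphic to $L$.
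We allow $M''=0$.

\emph{The top of $M'$.} Let $A'^{(1)}$ be the image of $M'$ in $M/D=A^{(1)}$. By \eqref{eq:psi}, the
submodule $\Psi(M')$ of $\Psi(M)\cong P$ is isomorphic to $\nabla(\sigma)$. By
Lemma \ref{lem:summands} it is the summand $\nabla(\lambda-\gamma)$ for some
$\gamma\in\{\alpha,\beta\}$. Exactness of $\Psi$ and Lemma \ref{lem:layers}.(c) show that $A'$ is the
image of this summand in $A$. Thus
\begin{equation}\label{eq:top}
\bar d(A')=d\big(\nabla(\lambda-\gamma)\big).
\end{equation}

\emph{The lower arrows.} The module $M''$ has no trivial $G_1$-composition factor. So it lies in $D$
and meets $B^{(1)}$ in zero. It therefore maps isomorphically onto a submodule $L\otimes Y'^{(1)}$ of
$L\otimes Y^{(1)}$, for some $Y'\subset Y$. The extension $D$ splits over this submodule. In other
words,
\begin{equation}\label{eq:kill}
\text{the map in Lemma \ref{lem:layers}.(a) vanishes on }Y'.
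\end{equation}

\emph{The upper arrows.} Let $\overline{M'}$ be the image of $M'$ in $M/B^{(1)}$. The module
\[
\big(\overline{M'}\cap(L\otimes Y^{(1)})\big)\big/\big(L\otimes Y'^{(1)}\big)
\]
is a subquotient of $L\otimes Y^{(1)}$. It is also a subquotient of $M'/M''$, on which $G_1$ acts
trivially. Hence it is zero, and $M/B^{(1)}$ contains the subextension
\[
0\to L\otimes Y'^{(1)}\to\overline{M'}\to A'^{(1)}\to 0.
\]
Consequently, the map in Lemma \ref{lem:layers}.(b) sends $A'$ into $\Ext^1_{G_1}(\K,L)\otimes Y'$.
Since the $\eta_i$ are linearly independent, we obtain
\begin{equation}\label{eq:inside}
\g\otimes\bar d(A')\subset Y'.
\end{equation}

Now combine \eqref{eq:kill} and \eqref{eq:inside}. Since the $\xi_i$ are linearly independent, we get
$\psi(g_ig\otimes t)=0$ for all $i$, all $g\in\g$ and all $t\in\bar d(A')$. The products $g_ig$ span
$S$. By \eqref{eq:top}, the map $um(1\otimes d)$ thus vanishes on $S\otimes\nabla(\lambda-\gamma)$.
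This contradicts Proposition \ref{prop:square}.(b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $M_r=\St_{r-1}\otimes M^{(r-1)}$, where $\St_0=\K$. By Steinberg's tensor product theorem,
\[
\St_r\otimes M_r\cong\St_{r-1}\otimes\Big(\St_{r-1}\otimes(\St\otimes M)^{(r-1)}\Big).
\]
This module is good by Proposition \ref{prop:good}, (F1) and (F2).

The $G_{r-1}$-module $\St_{r-1}$ is simple and projective. So the functor
$\Hom_{G_{r-1}}(\St_{r-1},-)^{(1-r)}$ is exact, and it sends $M_r$ to $M$. Write a $p^r$-restricted
weight as $\kappa=\kappa'+p^{r-1}\kappa''$, where $\kappa'$ is $p^{r-1}$-restricted and $\kappa''$ is
$p$-restricted. The functor sends $L(\kappa)\otimes\nabla(\sigma)^{(r)}$ to
$L(\kappa'')\otimes\nabla(\sigma)^{(1)}$ if $L(\kappa')=\St_{r-1}$, and to zero otherwise. A good
$(p,r)$-filtration of $M_r$ would therefore give a good $p$-filtration of $M$, contrary to
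Proposition \ref{prop:bad}.
\end{proof}

\section{Some conclusions}

\subsection{Other criteria}

\begin{proof}[Proof of Corollary \ref{cor:main}]
A class of modules defined by a condition as in (a) or (b) is closed under cokernels of injections.
This follows from (F1) in the first case, and from the long exact sequence in the second. But in
\[
0\to\nabla(\lambda)^{(1)}\xrightarrow{\;\delta\;}V\to M\to 0
\]
the first two terms have good $p$-filtrations, and the third has none.
\end{proof}

Having a good filtration is an open condition in families. The corresponding statement for good
$p$-filtrations is false.

\begin{proposition}
There is an algebraic family $M(c)$, $c\in\K$, of $G$-module structures on a fixed vector space such
that $M(c)$ has a good $p$-filtration if and only if $c=0$.
\end{proposition}

\begin{proof}
Repeat the construction of $M$ over $\K[c]$, with $m$ replaced by $cm$. The module $V$ is free over
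$\K[c]$, and $\delta$ is injective in every fiber. So the cokernel is free, and it defines the family.

For $c\neq 0$ the map $cm$ still satisfies Proposition \ref{prop:square}, so
Proposition \ref{prop:bad} applies. For $c=0$ the submodule $\nabla(\lambda)^{(1)}$ splits off from
$N'$. Then $M(0)$ is the pullback of $\overline N\otimes\nabla(\mu)^{(1)}$ along $d^{(1)}$, which is an
extension of $P^{(1)}$ by $L\otimes Y^{(1)}$.
\end{proof}

\subsection{A few words about other small groups}

\begin{remark}
For $\mathrm{SL}_2$, the $G_1$-endomorphism algebra of a projective indecomposable $G_1$-module is
$\K$ or $\K[x]/(x^2)$, with trivial $G$-action. The element $x$ is the loop attached to the lowest
digit in the quiver of \cite{TW}. In contrast, Proposition \ref{prop:loop} provides a whole module
$S^{(1)}$ of loops for $\mathrm{G}_2$. These loops move the higher digits, which is what allows them
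to undo the square.
\end{remark}

\begin{remark}\label{rem:others}
In rank two the square lowers weights by $\rho-st\rho$, where $s\neq t$ are the simple reflections.
Our construction needs this to be a weight of $L(\omega)\otimes L(\omega)^*$ for a fundamental weight
$\omega$. For $\mathrm{SL}_3$ the weight $\rho-st\rho$ is three times a fundamental weight, while the
available weights are the roots and zero. For $\mathrm{Sp}_4\cong\mathrm{Spin}_5$ it is conjugate to
$2\varepsilon_1+\varepsilon_2$ in the usual coordinates for $\mathrm{B}_2$, while the available weights
are at most $2\varepsilon_1$. So the construction gives nothing for these two groups.
\end{remark}

\section*{Table of notation}

\begin{center}
\begin{tabular}{c|p{11cm}}
Symbol & Description\\
\toprule
$\alpha,\beta,\theta$ & short simple root, long simple root, highest root\\
$\lambda,\mu$ & the weights $p\rho$ and $p\rho-\alpha-2\beta$\\
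$S$, $L$ & $\mathrm{Sym}^2\g$ and $L(p\theta-\beta)$\\
$\Psi$ & multiplicity space of the trivial $G_1$-module, Section \ref{sec:layers}\\
$P$, $Y$ & $\nabla(\lambda-\alpha)\oplus\nabla(\lambda-\beta)$ and $\g\otimes\nabla(\mu)$\\
$u,d,m$ & the two halves of the square and the returning map, Proposition \ref{prop:square}\\
$\eta,\xi$ & the arrows between $\K$ and $L$, Lemma \ref{lem:arrows}\\
$N$ & the module realizing the loop, Proposition \ref{prop:loop}\\
$V$, $M$ & a module with a good $p$-filtration and its quotient without one, Section \ref{sec:module}\\
\bottomrule
\end{tabular}
\end{center}

\end{document}
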